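\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathrm F}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\FH}{\mathrm{FH}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}

\title{Type FP does not imply type FH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a group $G$ of type $\FL(\Z)$ that has no free cocompact action on a connected complex with vanishing first and second homology, with coefficients in any non-zero ring. A subgroup of index six in $G$ acts freely and cocompactly on an acyclic $4$-complex. Thus, for every $n\ge3$ and every non-zero ring $R$, the property $\FP_n(R)$ is strictly weaker than the property $\FH_n(R)$ of Bestvina and Brady. Moreover, $\FH_n(R)$ is not invariant under quasi-isometry, or even commensurability. We also prove, for all normed rings, the conjecture of Bader, Kropholler and Vankov that homological filling functions are quasi-isometry invariants of groups of type $\FP_n(R)$.
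\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a non-zero unital ring. A group $G$ is of type $\FP_n(R)$ if the trivial $RG$-module $R$ has a free resolution that is finitely generated in degrees at most $n$. It is of type $\FL(R)$, respectively $\FP(R)$, if $R$ has a resolution of finite length by finitely generated free, respectively projective, modules.

Bestvina and Brady \cite{BB} introduced geometric versions of these conditions. A group $G$ is of type $\FH_n(R)$ if there is a free $G$-CW-complex $X$ with finitely many orbits of cells and $\widetilde H_i(X;R)=0$ for $i<n$. It is of type $\FH(R)$ if $X$ can be chosen $R$-acyclic. Taking cellular chains gives
\[
\FH_n(R)\Rightarrow\FP_n(R),\qquad \FH(R)\Rightarrow\FL(R)\Rightarrow\FP(R).
\]
The basic question is whether algebraic finiteness always comes from a space in this way.

\subsection*{Previous results}
The properties $\FP_n(R)$ and $\FH_n(R)$ coincide for $n\le2$; see \cite[\S2]{BKV}. Over $\Z$ they coincide for finitely presented groups, by the Hurewicz theorem \cite[VIII.7]{Br}. They also coincide for Bestvina--Brady groups \cite{BB}, and Leary's uncountably many groups of type $\FP(\Z)$ are all of type $\FH(\Z)$ \cite{Le}.

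Leary \cite[\S3]{Le} records that no example was known to distinguish $\FP(\Z)$, $\FL(\Z)$ and $\FH(\Z)$, or to distinguish $\FL(\Q)$ and $\FH(\Q)$. He also describes $K$-theoretic distinctions over fields, such as a crystallographic group that is $\FL(K)$ but not $\FH(K)$ for $K=\Q(e^{2\pi i/3})$. That group is of type $\FH_n(R)$ for all $n$ and $R$.

For $n\ge3$, the equivalence of $\FP_n(R)$ and $\FH_n(R)$ is stated as an open problem by Bader, Kropholler and Vankov \cite[\S2]{BKV} and by Weis \cite{We}. Both papers also raise the question whether $\FH_n(R)$ is a quasi-isometry invariant, as $\FP_n(R)$ is. We answer both questions negatively, with one group for all $n\ge3$ and all $R$.

\begin{mainthm}\label{A}
There is a torsion-free group $G$ with a normal subgroup $G^0$ of index $6$ such that:
\begin{enumerate}
\item $G$ is of type $\FL(\Z)$, with a resolution of length $4$;
\item $G^0$ acts freely and cocompactly on a $\Z$-acyclic $4$-dimensional CW-complex;
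\item $G$ is not of type $\FH_3(R)$ for any non-zero ring $R$.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{B}
Let $R$ be a non-zero ring and let $n\ge3$.
\begin{enumerate}
\item $\FP_n(R)$ does not imply $\FH_n(R)$, and $\FL(R)$ does not imply $\FH(R)$.
\item Neither $\FH_n(R)$ nor $\FH(R)$ is invariant under commensurability. In particular, neither is invariant under quasi-isometry.
\item Neither property is closed under group extensions, or under amalgamation over subgroups of type $\F$.
\item There is a group of type $\FL(\Z)$ that is not the quotient of a finitely presented group by a normal subgroup $S$ with $H_1(S;\Z)=H_2(S;\Z)=0$.
\end{enumerate}
\end{maincor}

Bader, Kropholler and Vankov conjectured that the homological filling functions $\FV^n_{R,G}$ over a normed ring $R$ are quasi-isometry invariants of groups of type $\FP_n(R)$. Extending work of Fletcher \cite{Fl} and Young \cite{Yo}, they proved this for groups of type $\FH_n(R)$ whose filling functions take finite values \cite{BKV}. By Theorem~\ref{A}, the hypothesis $\FH_n(R)$ is a real restriction. Weis \cite{We} replaced it by $\FP_n(R)$, still assuming finite values, and deduced the conjecture for discrete norms and for $\Z$. A short argument, independent of Theorem~\ref{A}, gives the full conjecture.

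\begin{mainthm}\label{C}
Let $R$ be any normed ring and let $n\ge2$. Quasi-isometric groups of type $\FP_n(R)$ have equivalent filling functions $\FV^n_R$. The same holds for the weighted filling functions of \cite{We}.
\end{mainthm}

\subsection*{Outline of the proof of Theorem~\ref{A}}
Our group $G$ is a direct limit of groups $Q_n$. Suppose that a finite complex has a $G$-cover with $H_1=H_2=0$. It then has $Q_n$-covers for all large $n$. For large $n$, the second homology of these covers and a $2$-step nilpotent quotient of their fundamental groups do not depend on the complex (Section~\ref{s:models}). We can therefore compute them from an explicit complex for $G^0$.

The fundamental group of the $Q_n$-cover turns out to have $H_2=0$, so its graded group algebra is free. Two specific elements of $Q_n$ act on it by outer automorphisms whose leading terms satisfy no relation. Hence no non-trivial word in these two elements lies in every term of the lower central series of the acting group (Section~\ref{s:leading}). But in constructing $G$ we identify one such word with the longitude of the trefoil group, which does lie in every term. The obstruction disappears in $G^0$ because the monodromy of the trefoil has order six up to inner automorphisms.

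\subsection*{Conventions}
We write $[g,h]=ghg^{-1}h^{-1}$, and $\gamma_jU$ for the lower central series of $U$. The letter $k$ denotes a field, and $I(U)$ is the augmentation ideal of $kU$. Recall that $I(U)/I(U)^2=H_1(U;k)$ and that $g-1\in I(U)^j$ for $g\in\gamma_jU$. A locally free group has no homology above degree $1$, so a perfect locally free group is acyclic.

\section{A locally free normal subgroup}\label{s:P}

Let
\[
\Phi=\langle\, a_i\ (i\in\Z)\mid a_i=[a_{i+1},a_{i+2}]\ (i\in\Z)\,\rangle .
\]
This is the direct limit of the free groups $\Phi_i$ with bases $\{a_i,a_{i+1}\}$. The map $\Phi_i\to\Phi_{i+1}$ is injective because the images of the two basis elements do not commute. So $\Phi=\bigcup_i\Phi_i$ is locally free, and it is clearly perfect. A normal subgroup containing $a_n$ contains $a_i$ for all $i\le n$.

\begin{prop}\label{p:P}
There is a group $P\supseteq\Phi$ with a finite $2$-dimensional classifying space and the following properties. Let $K_n$ be the normal closure of $a_n$ in $P$, and let $N$ be the ascending union $\bigcup_nK_n$.
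\begin{enumerate}
\item[(a)] $N$ is locally free and perfect.
\item[(b)] For every $n$ and every field $k$, the classes of $a_{n-1}$ and $a_n$ are linearly independent in $H_1(K_n;k)$.
\end{enumerate}
\end{prop}

We first prove the analogue of (b) inside $\Phi$.

\begin{lem}\label{l:Phi}
Let $\Psi_n$ be the normal closure of $a_n$ in $\Phi$. The classes of $a_{n-1}$ and $a_n$ are linearly independent in $H_1(\Psi_n;k)$.
\end{lem}

\begin{proof}
By shifting indices we may assume $n=0$. Let $b_i$ be the image of $a_i$ in $S=\Phi/\Psi_0$, so that $b_i=1$ for $i\le0$. The group $S$ is the direct limit of groups $S_m$, where $S_2=\langle b_1,b_2\mid[b_1,b_2]\rangle$ and
\[
S_{m+1}=\langle S_m,b_{m+1}\mid b_{m+1}b_mb_{m+1}^{-1}=b_{m-1}^{-1}b_m\rangle .
\]
There is a homomorphism $S_m\to\Z$ sending $b_m$ to $1$ and the earlier generators to $0$. So $b_m$ and $b_{m-1}^{-1}b_m$ have infinite order in $S_m$, and $S_{m+1}$ is an HNN extension of $S_m$. It follows that $b_i^{-1}b_{i+1}$ has infinite order in $S$ for all $i\ge0$. Therefore $b_{i+1}-b_i$ is not a zero divisor in $kS$ for $i\ge0$.

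Put $\mathcal M=kS\otimes_{k\Phi}I(\Phi)$ and $dg=1\otimes(g-1)$. Then $d(gh)=dg+g\,dh$, so $d$ induces a linear map $H_1(\Psi_0;k)\to\mathcal M$. The module $\mathcal M$ is the direct limit of the modules $\mathcal M_i=kS\otimes_{k\Phi_i}I(\Phi_i)$, and $\mathcal M_i$ is free on $da_i,da_{i+1}$. The map $\mathcal M_i\to\mathcal M_{i+1}$ is determined by
\[
da_i=(1-b_{i+1}b_{i+2}b_{i+1}^{-1})\,da_{i+1}+(b_{i+1}-b_i)\,da_{i+2},
\]
so it is injective for $i\ge0$. Hence $da_0$ freely generates a $kS$-submodule of $\mathcal M$. The same formula gives $da_{-1}=(1-b_1)\,da_0$. Since $b_1\neq1$, the elements $da_{-1}$ and $da_0$ are linearly independent over $k$.
\end{proof}

The group $P$ will be a twisted form of Leary's group $G_L(\emptyset)$ \cite{Le}. We study it through a coset complex, as in \cite{MMV}, using the chamber argument of Davis \cite{Da}.

Let $M$ be a connected flag complex, possibly infinite, and let $A_M$ be its right-angled Artin group. The vertices of a simplex $\sigma$ generate a free abelian subgroup $A_\sigma$. Let $X(M)$ be the order complex of the set of cosets $gA_\sigma$, ordered by inclusion, where $g\in A_M$ and $\sigma$ is a \emph{non-empty} simplex. Its simplices are the chains
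\[
gA_{\sigma_0}\subset\dots\subset gA_{\sigma_j},\qquad \sigma_0\subsetneq\dots\subsetneq\sigma_j .
\]
The cosets containing $g$ span a subcomplex $M_g$, called a \emph{chamber}. It is a copy of the barycentric subdivision of $M$, and the chambers cover $X(M)$.

\begin{lem}\label{l:chambers}
The complex $X(M)$ is connected. For suitable paths to the base point, its fundamental group is the free product of the groups $\pi_1M_g$, $g\in A_M$. If $M$ is contractible, so is $X(M)$.
\end{lem}

\begin{proof}
We use the normal form theorem for $A_M$; see \cite{HM}. A word is geodesic unless it has a subword $v^{\pm1}wv^{\mp1}$ in which every letter of $w$ commutes with $v$. Two geodesic words for the same element differ by a sequence of commutations.

For $g\ne1$, let $\tau(g)$ be the set of vertices $v$ such that some geodesic word for $g$ ends in $v^{\pm1}$. These vertices commute pairwise, so $\tau(g)$ is a non-empty simplex. If $\sigma$ meets $\tau(g)$, then $gA_\sigma$ contains an element shorter than $g$. Otherwise $|gh|=|g|+|h|$ for all $h\in A_\sigma$, and $g$ is the unique shortest element of $gA_\sigma$.

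Thus $M_g$ meets the union of the chambers $M_h$ with $|h|<|g|$ in the order complex of $\{\sigma:\sigma\cap\tau(g)\ne\emptyset\}$. This subcomplex also contains $M_g\cap M_h$ whenever $|h|=|g|$ and $h\neq g$. It is contractible, by the poset homotopies $\sigma\supseteq\sigma\cap\tau(g)\subseteq\tau(g)$.

So $X(M)$ is built from $M_1$ in stages. At stage $r$ the chambers $M_g$ with $|g|=r$ are attached along contractible subcomplexes of the previous stage, and they are otherwise disjoint. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:P}]
Let $\Pi=\Phi\rtimes\langle t\rangle$, where $ta_it^{-1}=a_{i+1}$. This is an ascending HNN extension of the free group $\Phi_0$. So it is the fundamental group of a finite aspherical $2$-complex, the mapping torus of a map of graphs. Let $L$ be a flag triangulation of this complex. Let $\widetilde L$ be its universal cover and put $\bar L=\Phi\backslash\widetilde L$. Both covers are flag complexes. Using the deck actions, form
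\[
\Gamma=A_{\widetilde L}\rtimes\Pi,\qquad \bar\Gamma=A_{\bar L}\rtimes\langle t\rangle,
\]
and let $q\colon\Gamma\to\bar\Gamma$ be the natural epimorphism. Let $\psi\colon\bar\Gamma\to\Z$ send $t$ and every vertex of $\bar L$ to $1$. Define
\[
P=\ker(\psi q),\qquad B=\ker\psi .
\]
Then $\Phi\subseteq\ker q\subseteq P$ and $P/\ker q=B$.

The group $\Gamma$ acts on the contractible complex $X(\widetilde L)$, with quotient the barycentric subdivision of $L$. Since $\Pi$ permutes the simplices of $\widetilde L$ freely, the stabiliser of a simplex $gA_{\sigma_0}\subset\dots\subset gA_{\sigma_j}$ is $gA_{\sigma_0}g^{-1}$, and it fixes that simplex pointwise. This stabiliser maps onto $\Z$ under $\psi q$. Hence $P$ has the same orbits as $\Gamma$, and the stabiliser in $P$ is free abelian of rank $\dim\sigma_0$.

The Borel construction \cite[\S\S6.1, 7.3]{Ge} now gives a classifying space for $P$ assembled from one piece $\Delta^j\times(S^1)^{\dim\sigma_0}$ for each orbit of simplices. There are finitely many orbits, and $j+\dim\sigma_0\le2$. So this classifying space is finite and $2$-dimensional.

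The map $q$ is injective on each stabiliser, so $\ker q$ acts freely on $X(\widetilde L)$. The quotient is $X(\bar L)$. Indeed, over a given simplex of the subdivision of $L$, the simplices of $X(\widetilde L)$ form the set $\Gamma/A_{\sigma_0}$ and those of $X(\bar L)$ form the set $\bar\Gamma/q(A_{\sigma_0})$. Therefore $\ker q=\pi_1X(\bar L)$.

Since $\bar\Gamma=B\rtimes\langle t\rangle$, the group $B$ permutes the chambers of $X(\bar L)$ simply transitively. For $p\in P$, the chamber $p\widetilde L_1$ is the universal cover of the chamber $q(p)\bar L_1$, with deck group $p\Phi p^{-1}$. So Lemma~\ref{l:chambers} gives elements $p_b\in P$, with $q(p_b)=b$ and $p_1=1$, such that
\[
\ker q=\mathop{\ast}_{b\in B}\,p_b\Phi p_b^{-1}.
\]
In particular $\ker q$ is the normal closure of $\Phi$ in $P$, which is $N$. A free product of perfect locally free groups is perfect and locally free. This proves (a).

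Let $r\colon N\to\Phi$ be the retraction that kills the factors with $b\ne1$. Every $p\in P$ has the form $\nu p_b$ with $\nu\in N$. So $r(pa_np^{-1})$ is either trivial or conjugate to $a_n$ in $\Phi$. Thus $r$ maps $K_n$ to $\Psi_n$ and fixes $a_{n-1}$ and $a_n$. Now (b) follows from Lemma~\ref{l:Phi}.
\end{proof}

We keep the notation $B=P/N$ and put $B_n=P/K_n$. As $N$ is acyclic, $B$ acts freely and cocompactly on an acyclic $2$-complex.

\section{The group $G$}\label{s:G}

\subsection*{Attaching the trefoil group}
Let $F(u,v)$ be free on $u,v$, and let $\varphi$ be the automorphism $u\mapsto v^{-1}$, $v\mapsto vu$. Put
\[
V=F(u,v)\rtimes_\varphi\langle\mu\rangle,\qquad c=[u,v].
\]
(These are the trefoil group and its longitude.) Modulo $[V,F(u,v)]$ we have $u=v^{-1}$ and $v=vu$, so $u=v=1$. Hence $F(u,v)=[V,F(u,v)]$, and
\begin{equation}\label{e:deep}
c\in\gamma_jV\quad\text{for all }j.
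\end{equation}
Direct calculation gives
\[
\varphi(c)=c,\qquad \varphi^3(u)=(vu)u^{-1}(vu)^{-1},\qquad \varphi^3(v)=(vu)v^{-1}(vu)^{-1}.
\]
So $\varphi^6$ is conjugation by $vuv^{-1}u^{-1}=c^{-1}$. With $z=c\mu^6$ we obtain
\[
V^0:=\langle u,v,\mu^6\rangle=F(u,v)\times\langle z\rangle .
\]

Form the amalgam over an infinite cyclic group
\[
\Lambda=P\ast_{a_0=c}V,
\]
and write $\iota\colon P\to\Lambda$ for the inclusion. The group $\Lambda$ has a finite $2$-dimensional classifying space. Define homomorphisms
\[
f\colon\Lambda\to B,\qquad f_n\colon\Lambda\to B_n\quad(n\ge2)
\]
to be the quotient maps on $P$ and to be trivial on $V$. They are well defined because $a_0\in K_n$.

Let $\Lambda^0$ be the kernel of the map $\Lambda\to\Z/6$ that kills $P$, $u$ and $v$ and sends $\mu$ to $1$. By Bass--Serre theory, $\Lambda^0$ is the amalgam of $V^0$ and the six groups $\mu^i\iota(P)\mu^{-i}$, $0\le i\le5$, over their common subgroup $\langle c\rangle$. Since $a_0=[a_1,a_2]$, there is a homomorphism
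\[
\tilde f\colon\Lambda^0\to P,\qquad
u\mapsto a_1,\quad v\mapsto a_2,\quad z\mapsto1,\quad \mu^i\iota(p)\mu^{-i}\mapsto p\quad(0\le i\le5).
\]
It lifts the restrictions to $\Lambda^0$ of $f$ and of all the $f_n$, because $a_1,a_2\in K_2$.

\subsection*{Partial conjugation}
Given a homomorphism $\alpha\colon\Sigma\to C$, let $C'$ be a second copy of $C$ and put
\[
\mathcal G(\alpha)=(C\ast C')\rtimes\Sigma .
\]
Here $s\in\Sigma$ acts on $C$ by conjugation by $\alpha(s)$, and acts trivially on $C'$. We have
\begin{equation}\label{e:amalgam}
\mathcal G(\alpha)=(C\rtimes\Sigma)\ast_\Sigma(C'\times\Sigma),\qquad C\rtimes\Sigma\cong C\times\Sigma,
\end{equation}
where the isomorphism is $(g,s)\mapsto(g\alpha(s),s)$. The group of Theorem~\ref{A} is
\[
G=\mathcal G(f)=(B\ast B')\rtimes\Lambda .
\]
We also put
\[
G^0=\mathcal G(f|_{\Lambda^0}),\qquad Q_n=\mathcal G(f_n),\qquad Q_n^0=\mathcal G(f_n|_{\Lambda^0}),\qquad E=\mathcal G(\tilde f).
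\]
The subgroup $G^0$ is normal of index $6$ in $G$. The group $G$ is the direct limit of the epimorphisms $Q_2\to Q_3\to\cdots$, and $Q_n^0$ is the preimage of $G^0$ in $Q_n$.

There are compatible epimorphisms from $E=(P\ast P')\rtimes\Lambda^0$ onto $Q_n^0$ and $G^0$. Their kernels are
\[
J_n=\ker(P\ast P'\to B_n\ast B_n'),\qquad J=\ker(P\ast P'\to B\ast B').
\]

\begin{lem}\label{l:J}
Let $n\ge2$ and let $k$ be a field.
\begin{enumerate}
\item[(a)] $J$ is acyclic, and $H_2(J_n;k)=0$.
\item[(b)] The elements $a_{n-1},a_n\in P$ and their copies $a'_{n-1},a'_n\in P'$ have linearly independent classes in $H_1(J_n;k)$.
\item[(c)] For $a\in K_n$, the element $\iota(a)\in\Lambda^0\subset E$ acts on the free factor $P$ by conjugation by $a$. It acts trivially on $P'$ and on $H_1(J_n;k)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the Kurosh subgroup theorem, $J$ is a free product of a free group and conjugates of $N$ and $N'$. So $J$ and its subgroup $J_n$ are locally free. The group $J$ is perfect, being the normal closure of the perfect groups $N$ and $N'$.

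(b) The two retractions of $P\ast P'$ onto its factors map $J_n$ to $K_n$ and $K'_n$. Apply Proposition~\ref{p:P}(b).

(c) Since $\tilde f\iota=\id_P$, the automorphism $\beta$ of $P\ast P'$ induced by $\iota(a)$ is as stated. As $a\in K_n$, we have $\beta(g)\in J_ng$ for every $g\in P\ast P'$. The group $J_n$ is generated by the elements $g\kappa g^{-1}$ with $\kappa\in K_n\cup K'_n$. Here $\beta(\kappa)$ is $a\kappa a^{-1}$ or $\kappa$. So $\beta$ sends each generator to a $J_n$-conjugate of itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(1) and (2)]
Both $B$ and $\Lambda$ have resolutions of length $2$ by finitely generated free modules over their integral group rings. The tensor product is such a resolution of length $4$ for $B\times\Lambda$. The Bass--Serre tree of \eqref{e:amalgam} gives an exact sequence
\[
0\to\Z[G/\Lambda]\to\Z[G/(B\rtimes\Lambda)]\oplus\Z[G/(B'\times\Lambda)]\to\Z\to0 .
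\]
Inducing the resolutions to $G$ and taking a mapping cone proves (1). In particular $G$ is torsion-free.

By \eqref{e:amalgam}, the group $E$ has a finite $4$-dimensional classifying space. Its cover with deck group $G^0=E/J$ is a classifying space for $J$, and so is acyclic. This proves (2).
\end{proof}

\section{Comparing finite models}\label{s:models}

Fix a field $k$. For a group $K$, let
\[
D(K)=\{g\in K: g-1\in I(K)^3\}
\]
be its third dimension subgroup over $k$. Every homomorphism $K\to K'$ maps $D(K)$ into $D(K')$. The algebra $kK/I(K)^3$ is unchanged when $K$ is replaced by $K/D(K)$. Consequently
\[
D(K/D(K))=1,\qquad H_1(K/D(K);k)=H_1(K;k).
\]

The notation in the rest of this section is independent of Section~\ref{s:G}. Let $Q$ be the direct limit of any sequence of epimorphisms $Q_n\to Q_{n+1}$ of finitely generated groups. We use two elementary facts.
\begin{itemize}
\item A homomorphism from a finitely presented group to $Q$ lifts to some $Q_m$. If it is onto, then the induced maps to $Q_n$ are onto for large $n$.
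\item Two homomorphisms from a finitely generated group to $Q_m$ that agree in $Q$ also agree in $Q_n$ for large $n$.
\end{itemize}

A \emph{$k$-model} for $Q$ is a finite connected CW-complex $Y$ with an epimorphism $\pi_1Y\to Q$ whose associated cover $Y_\infty$ satisfies
\[
H_1(Y_\infty;k)=H_2(Y_\infty;k)=0 .
\]
Thus $Q$ is of type $\FH_3(k)$ if and only if it has a $k$-model.

Given a $k$-model, put $E=\pi_1Y$ and fix compatible epimorphisms $E\to Q_n$, for $n$ large, that lift $E\to Q$. Let $J_n$ be their kernels and let $Y_n$ be the corresponding covers. The group $J=\bigcup_nJ_n=\pi_1Y_\infty$ has $H_1(J;k)=0$. Hence $I(J)=I(J)^3=\bigcup_nI(J_n)^3$, and so
\begin{equation}\label{e:union}
J=\bigcup_nD(J_n).
\end{equation}

\begin{prop}\label{p:compare}
Let $Y$ and $\widehat Y$ be $k$-models for $Q$, with associated data $E,J_n,Y_n$ and $\widehat E,\widehat J_n,\widehat Y_n$. For all sufficiently large $n$:
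\begin{enumerate}
\item[(a)] $H_2(Y_n;k)\cong H_2(\widehat Y_n;k)$;
\item[(b)] there are isomorphisms $\theta_n\colon E/D(J_n)\to\widehat E/D(\widehat J_n)$ that commute with the maps to $Q_n$, and $\theta_{n+1}$ is induced by $\theta_n$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The cellular chain complexes $C=C_*(Y_\infty;k)$ and $\widehat C=C_*(\widehat Y_\infty;k)$ consist of finitely generated free $kQ$-modules. After augmentation they are exact in degrees at most $2$. So there are chain maps $\alpha\colon C\to\widehat C$ and $\beta\colon\widehat C\to C$ in degrees at most $3$, and homotopies $\beta\alpha\simeq\id$ and $\alpha\beta\simeq\id$ in degrees at most $2$.

These data are finitely many finite matrices over $kQ=\varinjlim kQ_n$. Together with the boundary matrices they satisfy finitely many equations. Lift the matrices of the chain maps and homotopies to some $kQ_m$, and use the boundary matrices of $Y_m$ and $\widehat Y_m$. The equations then hold over $kQ_n$ for all large $n$. For such $n$, the lifted chain maps induce mutually inverse maps between $H_2(Y_n;k)$ and $H_2(\widehat Y_n;k)$.

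(b) By \eqref{e:union}, $Q$ is the direct limit of the groups $E/D(J_n)$, and also of the groups $\widehat E/D(\widehat J_n)$. As $E$ is finitely presented, $E\to Q$ lifts to compatible maps $E\to\widehat E/D(\widehat J_n)$ for large $n$. For larger $n$, these commute with the maps to $Q_n$. They then send $J_n$ into $\widehat J_n/D(\widehat J_n)$, and so they kill $D(J_n)$. This defines the homomorphisms $\theta_n$.

Define $\widehat\theta_n$ in the opposite direction in the same way. The maps $\widehat\theta_n\theta_n$ and $\theta_n\widehat\theta_n$ induce the identity on the direct limit $Q$. Since $E$ and $\widehat E$ are finitely generated, both maps are the identity for large $n$.
\end{proof}

\section{Leading terms of automorphisms}\label{s:leading}

The first lemma is a standard form of Stallings' theorem \cite{St}. We include the proof.

\begin{lem}\label{l:tensor}
Suppose that $H_2(K;k)=0$, and put $I=I(K)$. Then the graded algebra $\bigoplus_{j\ge0}I^j/I^{j+1}$ is the tensor algebra on $I/I^2=H_1(K;k)$.
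\end{lem}

\begin{proof}
We have $\Tor_1^{kK}(I,k)=H_2(K;k)=0$. The module $kK/I^j$ has a finite filtration whose quotients are trivial modules, so $\Tor_1^{kK}(I,kK/I^j)=0$. Hence multiplication $I\otimes_{kK}I^j\to I^{j+1}$ is an isomorphism. Applying $k\otimes_{kK}-$ shows that multiplication $(I/I^2)\otimes_k(I^j/I^{j+1})\to I^{j+1}/I^{j+2}$ is an isomorphism.
\end{proof}

The next lemma uses the leading-term calculus familiar from the work of Andreadakis \cite{An}. It needs the action only modulo $D(K)$, although its conclusion concerns words of arbitrary depth in the lower central series.

\begin{lem}\label{l:rigid}
Let $K$ be a normal subgroup of a group $U$. Suppose that $H_2(K;k)=0$ and that $U$ acts trivially on $H_1(K;k)$. Let $x,y,x',y'\in K$ have linearly independent classes in $H_1(K;k)$. Suppose that $\xi,\eta\in U$ satisfy the following congruences modulo $D(K)$:
\[
\begin{aligned}
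\xi g\xi^{-1}&\equiv xgx^{-1},&\quad \eta g\eta^{-1}&\equiv ygy^{-1}&\quad&\text{for }g\in\{x,y\},\\
\xi g\xi^{-1}&\equiv g,& \eta g\eta^{-1}&\equiv g&&\text{for }g\in\{x',y'\}.
\end{aligned}
\]
Then for every non-trivial element $w$ of the free group of rank two, there is $d\ge1$ such that $w(\xi,\eta)\notin K\cdot\gamma_{d+1}U$.
\end{lem}

\begin{proof}
Put $I=I(K)$, and let $T=\bigoplus_i I^i/I^{i+1}$ be the tensor algebra of Lemma~\ref{l:tensor}. Let $X,Y,X',Y'\in I/I^2$ be the classes of $x,y,x',y'$. We use the following fact.
\begin{itemize}
\item[$(*)$] A homogeneous element $Z\in T$ of positive degree that commutes with two linearly independent elements $X_1,X_2$ of degree one is zero.
\end{itemize}
Indeed, extend $X_1,X_2$ to a basis of $I/I^2$. The equation $ZX_i=X_iZ$ forces every monomial of $Z$ to begin with $X_i$. This cannot hold for both values of $i$ unless $Z=0$.

\emph{Step 1: symbols.}
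The group $U$ acts on $kK$ by conjugation. Extend this linearly to an action of $kU$. The induced action of $U$ on $T$ is trivial, since it is trivial in degree one. So an element $s\in I(U)^j$ maps $I^i$ into $I^{i+j}$ for every $i$, and it induces a linear map $\sigma_j(s)\colon T\to T$ of degree $j$. The map $\sigma_j$ is linear and vanishes on $I(U)^{j+1}$. Also $\sigma_{j+l}(ss')=\sigma_j(s)\sigma_l(s')$ for $s'\in I(U)^l$.

For $g\in U$, the map $\sigma_1(g-1)$ is a derivation of $T$, because $g$ acts by an algebra automorphism. If $\kappa\in K$ and $\kappa-1\in I^e$ has class $\bar\kappa\in I^e/I^{e+1}$, then
\begin{equation}\label{e:inner}
\sigma_e(\kappa-1)=\ad\bar\kappa ,
\end{equation}
where $(\ad Z)(Z')=ZZ'-Z'Z$. This follows from the identity
\[
\kappa a\kappa^{-1}-a=\bigl((\kappa-1)a-a(\kappa-1)\bigr)\kappa^{-1}.
\]

Put $\delta_\xi=\sigma_1(\xi-1)$ and $\delta_\eta=\sigma_1(\eta-1)$. Their values in degree one depend only on the action on $kK/I^3$. So the congruences show that both derivations kill $X'$ and $Y'$. They also show that $\delta_\xi$ and $\delta_\eta$ restrict to $\ad X$ and $\ad Y$ on the subalgebra $k\langle X,Y\rangle$, which they therefore preserve.

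\emph{Step 2: the symbol of $w(\xi,\eta)$.}
Let $w$ be a non-trivial element of the free group $F$ on $s_1,s_2$. Then $w-1\notin\bigcap_jI(F)^j$. In characteristic zero this is Magnus' theorem \cite[\S5.5]{MKS}. In characteristic $p$ it holds because $F$ is residually a finite $p$-group and finite $p$-groups have nilpotent augmentation ideals. So there are $d\ge1$ and a non-zero homogeneous non-commutative polynomial $W$ of degree $d$ over $k$ such that
\[
w-1\equiv W(s_1-1,s_2-1)\pmod{I(F)^{d+1}} .
\]
It follows that $w(\xi,\eta)-1\in I(U)^d$, with symbol
\[
\Delta:=\sigma_d\bigl(w(\xi,\eta)-1\bigr)=W(\delta_\xi,\delta_\eta).
\]
The map $\Delta$ kills $X'$ and $Y'$. On $k\langle X,Y\rangle$ it agrees with
\[
W(\ad X,\ad Y)=\sigma_d\bigl(w(x,y)-1\bigr)=\ad W(X,Y),
\]
where both equalities use \eqref{e:inner}. Since $T$ is a tensor algebra, $W(X,Y)\ne0$. By $(*)$ it does not commute with both $X$ and $Y$. Hence $\Delta\ne0$.

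\emph{Step 3: this symbol does not come from $K$.}
Suppose that $w(\xi,\eta)=\kappa g$ with $\kappa\in K$ and $g\in\gamma_{d+1}U$. As $g-1\in I(U)^{d+1}$, we have $\kappa-1\in I(U)^d$ and $\sigma_d(\kappa-1)=\Delta$. Also $\sigma_e(\kappa-1)=0$ for $e<d$. Thus $\sigma_e(\kappa-1)$ kills $X'$ and $Y'$ for all $1\le e\le d$.

If $\kappa-1\in I^e$ with $1\le e\le d$, then \eqref{e:inner} and $(*)$ give $\bar\kappa=0$, that is, $\kappa-1\in I^{e+1}$. Starting from $e=1$, we obtain $\kappa-1\in I^{d+1}$. So $\Delta=0$, contrary to Step~2.
\end{proof}

\section{The group $G$ is not of type $\FH_3$}\label{s:proof}

We return to the notation of Section~\ref{s:G}.

\begin{proof}[Proof of Theorem~\ref{A}(3)]
Suppose that $X$ is a free $G$-CW-complex with finitely many orbits of cells and $\widetilde H_i(X;R)=0$ for $i\le2$.

\emph{Step 1: reduction to a field.}
The augmented chain complex of $X$ over $R$ consists of free modules and is exact in degrees at most $2$. It therefore splits in that range, and it stays exact there after any change of rings $R\to R'$. If some prime $p$ is not invertible in $R$, take $R'=R/pR$ and $k=\mathbb F_p$. Otherwise take $R'=R$ and $k=\Q$. In both cases $R'$ is a non-zero $k$-algebra, and $\widetilde H_i(X;R')=\widetilde H_i(X;k)\otimes_kR'$. Hence $G\backslash X$ is a $k$-model for $G$.

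\emph{Step 2: comparison with the known model for $G^0$.}
Put $\Omega=\pi_1(G\backslash X)$. Lift $\Omega\to G$ to compatible epimorphisms $\Omega\to Q_n$ for large $n$, and call their kernels $\widehat J_n$. The finite complex $\widehat Y=G^0\backslash X$ is a $k$-model for $G^0=\varinjlim Q_n^0$. Its fundamental group $\widehat E$ is the preimage of $G^0$ in $\Omega$. The kernel of $\widehat E\to Q_n^0$ is the same group $\widehat J_n$.

A finite classifying space $Y$ for $E$ is another $k$-model for $G^0$. Its $Q_n^0$-cover is a classifying space for $J_n$. By Lemma~\ref{l:J}(a) and Proposition~\ref{p:compare}, there is $m\ge2$ such that for all $n\ge m$ we have $H_2(\widehat Y_n;k)=0$ and compatible isomorphisms
\[
\theta_n\colon E/D(J_n)\longrightarrow\widehat E/D(\widehat J_n)
\]
over $Q_n^0$. In particular, $\theta_n$ maps $J_n/D(J_n)$ onto $\widehat J_n/D(\widehat J_n)$. The second homology of a connected complex surjects onto that of its fundamental group, so
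\begin{equation}\label{e:H2}
H_2(\widehat J_n;k)=0\qquad(n\ge m).
\end{equation}
For $g\in E$ we write $\theta_n(g)$ for the image of its coset. Note that $D(\widehat J_n)$ is normal in all of $\Omega$.

\emph{Step 3: the action of the trefoil group.}
Choose lifts $\hat u,\hat v,\hat\mu\in\Omega$ of the elements $u,v,\mu\in\Lambda\subset Q_m$. Let $\widehat V$ be the subgroup they generate. For each $g$ in a finite generating set of $P\ast P'\subset E$, choose $\hat g\in\widehat E$ representing $\theta_m(g)$. Then $\hat g$ represents $\theta_n(g)$ for every $n\ge m$.

In $G$, the subgroup $V$ centralises $B\ast B'$, because $f(V)=1$. So the finitely many commutators $[\hat u,\hat g]$, $[\hat v,\hat g]$ and $[\hat\mu,\hat g]$ lie in the kernel of $\Omega\to G$. By \eqref{e:union}, they all lie in $D(\widehat J_n)$ for some $n\ge m$. Fix this $n$ and put $K=\widehat J_n$.

In $\Omega/D(K)$, the image of $\widehat V$ centralises $\theta_n(P\ast P')$. The latter group contains $\theta_n(J_n)=K/D(K)$. Therefore $\widehat V$ acts trivially on $H_1(K;k)$.

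\emph{Step 4: the contradiction.}
Choose $x,y,x',y'\in K$ and $\xi,\eta\in\widehat E$ representing, in this order, the images under $\theta_n$ of
\[
a_{n-1},\ a_n\in P,\qquad a'_{n-1},\ a'_n\in P',\qquad \iota(a_{n-1}),\ \iota(a_n)\in\Lambda^0 .
\]
Let $U\subseteq\Omega$ be generated by $K$, $\widehat V$, $\xi$ and $\eta$. We check the hypotheses of Lemma~\ref{l:rigid}, using $\theta_n$ to identify $J_n/D(J_n)$ with $K/D(K)$.
\begin{itemize}
\item $H_2(K;k)=0$, by \eqref{e:H2}.
\item The classes of $x,y,x',y'$ are linearly independent, by Lemma~\ref{l:J}(b).
\item The required congruences modulo $D(K)$ hold, by Lemma~\ref{l:J}(c).
\item $U$ acts trivially on $H_1(K;k)$, by Lemma~\ref{l:J}(c) and Step~3.
\end{itemize}

The element $a_0$ is a non-trivial element of the free group $\Phi_{n-1}$. Write it as $a_0=w(a_{n-1},a_n)$. The quotient $U/K$ is the subgroup of $\Lambda\subset Q_n$ generated by $V$, $\iota(a_{n-1})$ and $\iota(a_n)$. The image of $w(\xi,\eta)$ in it is $\iota(a_0)=c$. By \eqref{e:deep}, this image lies in $\gamma_j(U/K)$ for every $j$. So $w(\xi,\eta)\in K\cdot\gamma_jU$ for every $j$, which contradicts Lemma~\ref{l:rigid}.
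\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
The properties $\FL(\Z)$ and $\FH(\Z)$ imply $\FL(R)$ and $\FH(R)$, respectively. So (1) and (2) follow from Theorem~\ref{A}.

For (3), the group $\Lambda$ is of type $\F$. The groups $B\ast B'$ and $B\times\Lambda$ are of type $\FH(\Z)$, being quotients of groups of type $\F$ by the acyclic groups $J$ and $N$. The group $G$ is an extension with kernel $B\ast B'$ and quotient $\Lambda$. By \eqref{e:amalgam} it is also an amalgam of two copies of $B\times\Lambda$ over $\Lambda$.

For (4), suppose that $G=\Omega/S$ with $\Omega$ finitely presented and $H_1(S;\Z)=H_2(S;\Z)=0$. Let $X$ be the $G$-cover of a finite presentation complex of $\Omega$. Then $H_1(X;\Z)=0$. Since $G$ is of type $\FP_3(\Z)$, the $\Z G$-module $H_2(X;\Z)$ is finitely generated \cite[VIII.4.3]{Br}. Since $H_2(S;\Z)=0$, every class in it is spherical, by Hopf's theorem \cite[II.5.2]{Br}. Attaching finitely many free orbits of $3$-cells would then show that $G$ is of type $\FH_3(\Z)$.
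\end{proof}

\section{Filling functions}\label{s:filling}

A \emph{normed ring} is a ring $R$ with a function $|\cdot|\colon R\to[0,\infty)$ that vanishes exactly at $0$ and is subadditive and submultiplicative. In this section $G$ is any group of type $\FP_n(R)$, with word length $\ell$.

Take a free $RG$-resolution $C_*\to R$ with chosen finite bases in degrees at most $n$, with $C_0=RG$ and the usual augmentation. For a chain $c=\sum r_{g,b}\,gb$, where $g\in G$ and $b$ runs over the basis, put $\|c\|=\sum|r_{g,b}|$. The filling function is
\[
\FV^n_{R,G}(l)=\sup_{\substack{z\in C_{n-1},\ \partial z=0\\ \|z\|\le l}}\ \inf_{\partial e=z}\|e\|\ \in[0,\infty].
\]
The weighted filling function is defined in the same way from the norm $\sum|r_{g,b}|(1+\ell(g))$. Write $F_1\preccurlyeq F_2$ if there is a constant $A$ with $F_1(l)\le AF_2(Al+A)+Al+A$ for all $l$. Two functions are \emph{equivalent} if this holds in both directions. Up to equivalence, the filling functions do not depend on the resolution \cite[Lemma~2.12]{BKV}, \cite[\S2]{We}.

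The proof below follows the usual comparison by chain maps and homotopies, as in \cite{BKV,We}. The additional observation is that only finitely many cycles, up to translation, need to be filled when these maps are constructed. So no hypothesis on the values of the filling functions is needed.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $G$ and $G'$ have resolutions $C$ and $C'$ as above. We work in degrees at most $n$. Let $\phi\colon G\to G'$ be Lipschitz for the left-invariant word metrics. Call an $R$-linear map $\alpha\colon C_i\to C'_j$ \emph{$\phi$-finite} if the set
\[
\{\phi(g)^{-1}\alpha(gc):g\in G\}
\]
is finite for every $c\in C_i$. It suffices to check this when $c$ is a basis element, because $\{\phi(g)^{-1}\phi(gh):g\in G\}$ is finite for each $h\in G$. We record four properties.
\begin{enumerate}
\item[(i)] Sums and differences of $\phi$-finite maps are $\phi$-finite, and $RG$-linear maps are $\id$-finite. The notion is unchanged if $\phi$ is moved a bounded distance. These statements follow directly from the definition.
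\item[(ii)] If $\alpha$ is $\phi$-finite and $\beta$ is $\phi'$-finite, then $\beta\alpha$ is $\phi'\phi$-finite. Indeed $\alpha(gc)=\phi(g)c'$ with $c'$ in a finite set, and we apply the definition for $\beta$ to each $c'$.
\item[(iii)] A $\phi$-finite map is bounded for both norms. Indeed $\alpha(gb)=\phi(g)c'$ with $c'$ in a finite set. So its norm is bounded independently of $g$, and its weighted norm is at most a constant times $1+\ell(g)$. Now use subadditivity and submultiplicativity.
\item[(iv)] Suppose that $j<n$ and that $\alpha\colon C_i\to C'_j$ is $\phi$-finite with image in $\partial C'_{j+1}$. Then $\alpha=\partial\tilde\alpha$ for some $\phi$-finite $\tilde\alpha$. To see this, choose one filling $e(c')$ for each of the finitely many elements $c'=\phi(g)^{-1}\alpha(gb)$, and put $\tilde\alpha(gb)=\phi(g)e(c')$.
\end{enumerate}

Now let $\phi\colon G\to G'$ be a quasi-isometry with quasi-inverse $\phi'$. Both maps are Lipschitz. Let $\alpha_0$ and $\beta_0$ be their $R$-linear extensions, which preserve the augmentations. By (ii) and (iv), these extend to a $\phi$-finite chain map $\alpha\colon C\to C'$ and a $\phi'$-finite chain map $\beta\colon C'\to C$ in degrees at most $n$. By (i) and (ii), $\beta\alpha$ is $\id$-finite. Starting from $s_{-1}=0$, property (iv) gives $\id$-finite maps $s_i\colon C_i\to C_{i+1}$, for $i<n$, with
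\[
\partial s_i=\id-\beta_i\alpha_i-s_{i-1}\partial .
\]
By (iii), some constant $A>0$ bounds all these maps for both norms.

Let $z\in C_{n-1}$ be a cycle. If $e$ fills $\alpha_{n-1}z$, then $\beta_ne+s_{n-1}z$ fills $z$ and has norm at most $A\|e\|+A\|z\|$. Since $\|\alpha_{n-1}z\|\le A\|z\|$, we obtain
\[
\FV^n_{R,G}(l)\le A\,\FV^n_{R,G'}(Al)+Al
\]
as an inequality in $[0,\infty]$. The same argument applies to the weighted norm. Exchanging $G$ and $G'$ completes the proof.
\end{proof}

\end{document}
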